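\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\m{{\mathfrak m}}\def\n{{\mathfrak n}}\def\p{{\mathfrak p}}
\def\fa{{\mathfrak a}}\def\fb{{\mathfrak b}}
\def\cA{{\mathcal A}}\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}\def\cJ{{\mathcal J}}\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}\def\cR{{\mathcal R}}\def\KK{{\mathbb K}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{remark}[theorem]{Remark}

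\begin{document}

\title[Bounds from two intersection numbers]
{Bounds on Normal Polarized Varieties from Two Intersection Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the numbers $L^d$ and $K_V\cdot L^{d-1}$ leave only finitely many
possibilities for the Hilbert polynomial of a normal polarized variety $(V,L)$ of
dimension $d$, and that they bound the power of $L$ needed to embed $V$. The
characteristic is fixed but arbitrary, and the singularities are unrestricted.
This extends a theorem of Koll\'ar and Matsusaka on smooth complex varieties.
\end{abstract}

\maketitle

\section*{Introduction}

Let $V$ be a normal projective variety of dimension $d$ over an algebraically
closed field $k$, and let $L$ be an ample line bundle on $V$. For a coherent sheaf
$F$ we write $F(t)=F\otimes L^t$ and $P_F(t)=\chi(F(t))$, and we set
$P_V=P_{\cO_V}$. The Hilbert polynomial of $V$ begins
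$$P_V(t)=\frac{L^d}{d!}\,t^d-\frac{K_V\cdot L^{d-1}}{2(d-1)!}\,t^{d-1}+\cdots.$$
These two coefficients can be read off from a general complete intersection curve,
which misses the singular locus. The later ones depend on the singularities.

In 1972, Matsusaka \cite{M1} proved that if $V$ is smooth of characteristic zero,
then $L^t$ is very ample once $t$ exceeds a bound depending only on $P_V$. It was
later found that most of $P_V$ is not needed:

\begin{theorem}[Koll\'ar--Matsusaka, 1983 \cite{KM}]\label{km}
Assume that $k$ has characteristic zero.
\newline 1) The difference $|h^0(V,L^t)-L^dt^d/d!|$ is bounded by a polynomial in
$t$ of degree at most $d-1$ which depends only on $d$, $L^d$ and $K_V\cdot L^{d-1}$.
\newline 2) If $V$ is smooth, then these three numbers allow only finitely many
polynomials $P_V$. Hence they bound the power of $L$ needed to embed $V$.
\end{theorem}

The first statement holds for every normal variety. The second rests on Kodaira
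vanishing, which fails both for singular varieties and in positive characteristic.
This leaves the following problem.

\begin{question}\label{question}
Does Theorem \ref{km} (2) hold for all normal varieties, and in every
characteristic?
\end{question}

The earlier work known to us restricts either the dimension or the singularities.
Given the whole Hilbert polynomial, Koll\'ar \cite{K} proved boundedness for reduced
surfaces in any characteristic and for normal threefolds in characteristic zero.
Matsusaka \cite{M2} treated rational singularities in characteristic zero; see
\cite[3.5, 3.6]{A} for a summary of the classical results. There are effective
bounds for smooth complex varieties \cite{Siu}, and results for the singularities
of the minimal model program \cite{B}. In positive characteristic, Di Cerbo and
Fanelli \cite{DF} gave an effective answer for smooth surfaces.

Our main result answers Question \ref{question} affirmatively.

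\begin{theorem}\label{mainintro}
Fix integers $d\geq1$, $v$ and $\kappa$, and let $p$ be zero or a prime. There is
an integer $m=m(d,v,\kappa,p)$ with the following property. Let $V$ be a normal
projective variety of dimension $d$ over an algebraically closed field of
characteristic $p$, and let $L$ be an ample line bundle with
$$L^d\leq v\qquad\text{and}\qquad K_V\cdot L^{d-1}\leq\kappa.$$
Then for all $t\geq m$, the bundle $L^t$ is very ample and $H^i(V,L^t)=0$ for
$i>0$. Moreover, only finitely many polynomials $P_V$ occur.
\end{theorem}

For instance, normal Gorenstein varieties with ample canonical class, of given
dimension and volume, form a bounded family however bad their singularities are
(Corollary \ref{volume}).

Part of the method resembles work of Celikbas, Dao, Huneke and Zhang on Hilbert--Kunz
multiplicities \cite[Corollary 2.2, Proposition 3.4, Corollary 3.5]{CDHZ}. They
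adjoin a root of a parameter and obtain a chain of integrally closed ideals. Each
step of the chain satisfies a one-sided estimate in terms of rank, and the total is
known, so a single step can be controlled. In Section 2 we use the chain given by
the roots of a section of a power of $L$, and apply similar reasoning first to numbers
of sections and then to Hilbert polynomials. The outcome is an upper bound for
$P_V$ in a lexicographic sense. Section 1 supplies the sections needed to start.

The matching lower bound is proved in Section 3, and it is there that normality is
decisive. We embed a free sheaf in a sheaf whose Hilbert polynomial we understand,
with torsion-free cokernel, and apply the upper bound to the cokernel.

Our proof gives no explicit value for $m$, and it does not show that $m$ can be
chosen independently of $p$.

\section{Estimates for Global Sections}

In this section we prove the lower bound of Theorem \ref{km} (1) in every
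characteristic. Varieties are integral. Extending the ground field does not affect
our statements, so we assume throughout the paper that $k$ is uncountable. We begin
with two upper bounds. The first is classical.

\begin{lemma}\label{degree}
Let $W$ be a projective variety of dimension $n$, let $M$ be a nef line bundle on
$W$, and let $A$ be the pullback of an ample line bundle under a birational
morphism. If $0\neq U\subseteq H^0(W,M)$ defines a rational map whose image has
dimension $j$, then $\dim U\leq M^jA^{n-j}+j$.
\end{lemma}

\begin{proof}
After blowing up, $M=M_0+B$ with $B$ effective and $M_0$ generated by $U$. The
image $Y$ is nondegenerate, so $\dim U\leq\deg Y+j$. The class $M_0^j$ is
represented by an effective cycle supported on $\deg Y$ general fibers, and $A$ has
positive degree on each of them. Hence $\deg Y\leq M_0^jA^{n-j}\leq M^jA^{n-j}$.
\end{proof}

\begin{lemma}\label{count}
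Let $(V,L)$ be a normal polarized variety of dimension $d\geq1$, and let $G$ be an
effective Weil divisor of degree $\delta=G\cdot L^{d-1}$. Then for $t\geq1$,
$$h^0(G+tL)\leq h^0(tL)+\delta\big((\delta(t+\delta))^{d-1}+d\big).$$
\end{lemma}

\begin{proof}
By induction on $\delta$, it suffices to find a component $W$ of $G\neq0$ such that
$U=H^0(G+tL)/H^0(G-W+tL)$ has dimension at most $(\delta(t+\delta))^{d-1}+d$. We
may assume that $d\geq2$ and that $U\neq0$ for every $W$.

Let $V'\to V$ be the normalized blowup of the subsheaf of $\cO(G+tL)$ generated by
$\cO(tL)$ and the global sections, and let $M$ be the resulting line bundle on
$V'$. It is nef, being a quotient of a sum of nef line bundles. We have $M=tL+G'$,
where $G'$ is effective and pushes forward to $G$. Set $v=L^d$, and let $W'$ be the
strict transform of a component $W$. The Hodge index theorem gives
$$M L^{d-2}W'\leq ML^{d-2}(M-tL)\leq\frac{(tv+\delta)^2}{v}-t(tv+\delta)
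\leq\delta(t+\delta).$$
The numbers $M^jL^{d-1-j}W'$ form a log-concave sequence, in any characteristic
\cite[Section 1.6]{L}. They are therefore at most $(\delta(t+\delta))^j$ for
$j\geq1$. Since $U$ embeds in $H^0(W',M)$, Lemma \ref{degree} finishes the proof.
\end{proof}

In characteristic $p>0$ we produce sections with the trace of Frobenius. We write
$q$ for a power of $p$.

\begin{definition}
Let $(V,L)$ be a polarized variety of characteristic $p>0$ with function field
$\KK$. Fix a nonzero rational section of $L$, so that $H^0(V,L^n)\subseteq\KK$. A
\emph{Frobenius system of weight $\lambda\geq1$} is a sequence of
finite-dimensional subspaces $\cA_n\subseteq\KK$, with $\cA_0=k$ and
$\cA_m\cA_n\subseteq\cA_{m+n}$, such that:
\begin{enumerate}
\item[(a)] for $n\gg0$ there is $u_n\in\KK^\times$ with
$u_nH^0(V,L^n)\subseteq\cA_n$;
\item[(b)] for $q\gg0$ there are an integer $0\leq n_q\leq\lambda q$ and a nonzero
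additive map $\varphi_q:\KK\to\KK$, satisfying $\varphi_q(a^qb)=a\varphi_q(b)$,
such that $\varphi_q(\cA_{qn-n_q})\subseteq\cA_n$ whenever $qn>n_q$.
\end{enumerate}
\end{definition}

The next proof combines the gap argument of Ein, K\"uchle and Lazarsfeld \cite{EKL}
with Schwede's $F$-adjunction \cite{Sch}. Cutting out a center separately for each
$q$ is an idea of Cascini, Tanaka and Xu \cite{CTX}, modeled on \cite{AS}. See also
\cite{MS}, and \cite{R} for related bounds in low dimension.

\begin{proposition}\label{span}
There is a number $\gamma_d$, depending only on $d=\dim V$, with the following
property. For every Frobenius system of weight $\lambda$, all $q\gg0$ and all
$n\geq\gamma_d\lambda q$, the space $\cA_n$ spans $\KK$ over $\KK^q$.
\end{proposition}

\begin{proof}
We construct an increasing sequence $\gamma_d$, starting from $\gamma_0=1$. Let
$d\geq1$, and set $\gamma=\gamma_{d-1}$ and $\theta=1/(2\gamma+2)$. Choose a very
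general smooth point $x\in V$. Then the chosen section generates $L$ at $x$, all
$\cA_n$ lie in $\cO_x$, the $u_n$ are units at $x$, and each $\varphi_q$ generates
$\Hom_{\cO_x}(\cO_x^{1/q},\cO_x)$ over $\cO_x^{1/q}$.

For $0<\alpha\leq1/2$ put $\cA_n(\alpha)=\cA_n\cap\m_x^{\lceil\alpha n\rceil}$.
Let $\fb(\alpha)\subseteq\m_x$ be the ideal generated by these spaces for $n\geq1$.
It is nonzero by (a) and a dimension count. The heights of the ideals
$\fb(\theta^j/2)$, $0\leq j\leq d$, are nondecreasing and lie between $1$ and $d$.
So there are $\alpha\geq\theta^d/2$ and a prime $\p$ which is minimal over both
$\fb(\alpha)$ and $\fb(\theta\alpha)$. Let $Z\subsetneq V$ be the corresponding
subvariety, and let $(O,\n,\KK_Z)$ be the regular local ring $(\cO_x)_\p$.

Choose $N$ such that $\fa=\cA_N(\alpha)O$ is $\n$-primary, and $h$ such that
$\n^h\subseteq\fa$. By (a), $\n$ has generators $y_1,\dots,y_l$ lying in a single
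$\cA_{n_0}$. Let $\nu(q)$ be the largest $j$ with $\fa^j\not\subseteq\n^{[q]}$. The
sequence $N\nu(q)/q$ is nondecreasing and bounded; let $c$ be its limit. Call a
product of at most $\nu(q)$ elements of $\cA_N(\alpha)$ and fewer than $h$ of the
$y_i$ a \emph{monomial}. For $q\gg0$, each monomial lies in some $\cA_m$ with
$m\leq(c+1)q$.

Take a product of $\nu(q)$ elements of $\cA_N(\alpha)$ outside $\n^{[q]}$. It is
multiplied into $\n^{[q]}$ by $\n^h$. Multiplying it by suitable $y_i$, we obtain a
monomial $f\in\cA_{m_q}$ with
$$f\notin\n^{[q]},\qquad\n f\subseteq\n^{[q]},\qquad\ord_xf\geq\alpha N\nu(q).$$
The map $g\mapsto\varphi_q(fg)$ sends $\n$ into $\n$, but does not send $O$ into
$\n$. It therefore induces a nonzero map $\psi_q:\KK_Z\to\KK_Z$. With these maps,
the images of the $\cA_n$ form a Frobenius system on $Z$ of weight
$\lambda'=\lambda+c+1$; condition (a) follows from Serre vanishing. By induction,
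\begin{equation}\label{onZ}
\cA_n\text{ spans }\KK_Z\text{ over }\KK_Z^q\quad\text{for }q\gg0\text{ and }
n\geq\gamma\lambda'q.
\end{equation}

We now bound $c$. Set $b=\lceil(\gamma+1)\lambda'\rceil$. By \eqref{onZ} there is
$g\in\cA_{qb-n_q-m_q}$ whose image is not killed by $\psi_q$. Then
$s=\varphi_q(fg)$ lies in $\cA_b$ but not in $\p$. Since
$\cA_b(\theta\alpha)\subseteq\p$, we have $\ord_xs<\theta\alpha b$. On the other
hand, $\m_x^M\subseteq(\m_x^j)^{[q]}$ for $j=\lfloor M/q\rfloor-d+1$, so
$\ord_xs\geq\alpha N\nu(q)/q-d$. Letting $q\to\infty$ gives
$$c-d/\alpha\leq\theta b\leq(\lambda+c+2)/2.$$
Hence $c\leq2d/\alpha+\lambda+2$, and $\lambda'\leq(4d\theta^{-d}+5)\lambda$.

Finally, let $n\geq(\gamma+1)\lambda'q$. Filter $O/\fa^{\nu(q)+1}$ by the ideals
$\fa^j\n^i+\fa^{j+1}$. Each successive quotient is spanned over $\KK_Z$ by
monomials. By \eqref{onZ} it is then spanned over $\KK_Z^q$ by elements of
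$\cA_n$. Thus $O=O^q\cA_n+\n^{[q]}$, and Nakayama's lemma over $O^q$ gives
$O=O^q\cA_n$. We may take $\gamma_d=(\gamma+1)(4d\theta^{-d}+5)$.
\end{proof}

In characteristic zero we set $\omega^\circ=\pi_*\omega_{V'}\subseteq\cO(K_V)$,
where $\pi:V'\to V$ is any resolution of singularities. The vanishing theorems of
Grauert--Riemenschneider and Kawamata--Viehweg \cite[Section 4.3]{L} give
$P_{\omega^\circ}(t)=h^0(\omega^\circ(t))$ for $t\geq1$.

\begin{theorem}\label{RR}
There is a number $C=C(d,v,\kappa)$ such that every normal polarized variety of
dimension $d\geq1$ with $L^d\leq v$ and $K_V\cdot L^{d-1}\leq\kappa$ satisfies
$K_V\cdot L^{d-1}\geq-C$ and
$$h^0(V,L^t)\geq L^dt^d/d!-Ct^{d-1}\qquad\text{for all }t\geq1.$$
In characteristic zero, the coefficients of $P_{\omega^\circ}$ are also bounded by
$C$ in absolute value.
\end{theorem}

\begin{proof}
Suppose first that $p=0$. The polynomial $P_{\omega^\circ}$ is nonzero at some
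$t_0\in\{1,\dots,d+1\}$. So there is an effective $G\sim K_V+t_0L$, of degree at
most $\kappa+(d+1)v$, and $0\leq P_{\omega^\circ}(t+t_0)\leq h^0(G+tL)$ for
$t\geq1$. Lemmas \ref{degree} and \ref{count} bound these values for
$t=1,\dots,d+1$, and hence bound the coefficients of $P_{\omega^\circ}$. Its leading
term is $L^dt^d/d!$, so Lemma \ref{count} gives the estimate for $h^0(V,L^t)$. The
lower bound on $K_V\cdot L^{d-1}$ holds because $G$ is effective.

Now let $p>0$. Call a Weil divisor $B$ big if $nB-L$ has a nonzero section for some
$n>0$. In that case all large multiples of $B$ have nonzero sections. Let
$\Lambda\geq1$ be the least integer such that $K_V+(\Lambda-1)L$ is big. Put
$D=K_V+\Lambda L$ and $\cA_n=H^0(nD)$; then (a) holds. For every Weil divisor $B$,
the trace of Frobenius gives a map $\Tr:H^0(K_V+qB)\to H^0(K_V+B)$. Choose
$0\neq\tau_q\in H^0((q-1)\Lambda L)$. The map $\varphi_q(f)=\Tr(\tau_qf)$ sends
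$\cA_{qn-(q-1)}$ to $\cA_n$. So we have a Frobenius system of weight $1$.

Set $\mu=\lceil\gamma_d\rceil$. By Proposition \ref{span}, for $q\gg0$ the space
$\cA_{\mu q}$ contains a basis $g_1,\dots,g_{q^d}$ of $\KK$ over $\KK^q$. For
$t\geq1$, the semilinear map
$$H^0(K_V+qtL)\to H^0(K_V+\mu D+tL)^{\oplus q^d},\qquad f\mapsto(\Tr(g_if))_i,$$
is then injective. Dividing dimensions by $q^d$ and letting $q\to\infty$, we get
\begin{equation}\label{adjoint}
h^0(K_V+\mu D+tL)\geq L^dt^d/d!.
\end{equation}
In particular there is an effective $G\sim(\mu+1)K_V+(\mu\Lambda+1)L$, and $G+L$ is
big. If $\Lambda\geq2\mu+4$, then $(\mu+1)(\Lambda-2)\geq\mu\Lambda+2$, so
$K_V+(\Lambda-2)L$ is big, contrary to the choice of $\Lambda$. Thus
$\Lambda\leq2\mu+3$. This bounds the degree of $G$ from above and
$K_V\cdot L^{d-1}$ from below. Now apply Lemma \ref{count} to \eqref{adjoint}.
\end{proof}

\section{Integrally Closed Chains from Radical Extensions}

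The results of this section hold in any characteristic. To keep track of uniform
bounds we use ultrafilters, in the manner of \cite{DS}.

\begin{discussion}\label{ultra}
Fix a nonprincipal ultrafilter on $\mathbb N$. From now on each field, scheme,
sheaf or section is a sequence of such objects, and we omit the index. An assertion
is said to hold if it holds on a set of indices belonging to the ultrafilter. A
bounded integer thus has a single value, and we call it a \emph{constant}. Limits
as $t\to\infty$ are taken over constants $t$. The phrase ``for all $t\geq t_0$''
means that a single set of indices works for every integer $t\geq t_0$.

All schemes are projective, of constant dimension, and carry an ample line bundle
$L$, which is pulled back along finite morphisms. Degrees are taken with respect to
$L$. For a sheaf $E$ on a scheme of dimension $d$, let $e(E)$ be $d!$ times the
coefficient of $t^d$ in $P_E$.

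A polynomial is \emph{bounded} if all its coefficients are. We write $P\preceq0$ if
either $P$ is bounded, or its highest unbounded coefficient tends to $-\infty$. This
property is unchanged by a constant shift of $t$. It is preserved by sums, and a sum
of such polynomials is bounded only if each summand is bounded.
\end{discussion}

\begin{definition}
Let $V$ be a normal variety, let $N\geq1$ and $a$ be constants, and let $s$ be a
nonzero rational section of $L^a$. The associated \emph{root sheaf} is
$\cR=\cO_V(\lfloor\dv(s)/N\rfloor)$. Its sections are the rational functions $f$
for which $f^Ns$ is regular.

Let $X$ be reduced and equidimensional of dimension $d$. An \emph{envelope} on $X$
is a sheaf $\cG=\bigoplus_{j=1}^r\nu_{j*}\cR_j$. Here $r$ is a constant, $\cR_j$ is a
root sheaf on a normal variety $V_j$ of dimension $d$ and bounded degree, and the
morphisms $\nu_j:V_j\to X$ are finite and jointly surjective.
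\end{definition}

Constant powers of $L$ are root sheaves. If $f_0$ is a nonzero section of $\cR(t)$,
then $f\mapsto ff_0^{N-1}s$ is injective, so
\begin{equation}\label{power}
h^0(\cR(t))\leq h^0(V,L^{a+Nt}).
\end{equation}
For a section $\sigma$ of $L^m$ we write $\sigma F$ for the image of $F(-m)$ in $F$.

The following is analogous to the chain in \cite[Proposition 3.4]{CDHZ}. For
$\cR=\cO_V$, its terms are contracted from the integral closures of the ideals
$(y^i)$ in the radical extension $y^{N'}=\sigma$.

\begin{proposition}\label{chain}
Let $\cR$ be a root sheaf on a normal variety $V$ of dimension $d\geq1$ and bounded
degree. Let $0\neq\sigma\in H^0(V,L^m)$, with $m\geq1$ a constant, and write
$\dv(\sigma)=\Gamma=\sum a_jW_j$. There is a chain of constant length from $\cR$
down to $\sigma\cR$, whose associated graded sheaf embeds in a direct sum of
pushforwards of root sheaves on the normalizations $W_j^\nu$. Exactly $a_j$ summands
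come from $W_j^\nu$. If $\cR=\cO_V$, the first quotient is
$\cO_{\Gamma_{\rm red}}$.
\end{proposition}

\begin{proof}
Since $\sum a_j\deg W_j=mL^d$, the $a_j$, the degrees of the $W_j$ and their number
are bounded. Let $\Delta=\dv(s)/N$, and let $\delta_j$ be its coefficient along
$W_j$. Choose a constant $N'$ divisible by every $Na_j$. Put
$$\cR^w=\cO_V(\lfloor\Delta-w\Gamma\rfloor),\qquad w=0,\tfrac1{N'},\dots,1.$$
Then $\cR^0=\cR$ and $\cR^1=\sigma\cR$. In passing from $w$ to $w+1/N'$, the
coefficient of $W_j$ drops by one if $\delta_j-wa_j$ is an integer, and is unchanged
otherwise. It drops for exactly $a_j$ values of $w<1$.

For such a pair $(w,j)$, let $f_0$ generate $\cR^w$ at the generic point of $W_j$.
Then $s'=f_0^{N'}s^{N'/N}\sigma^{-N'w}$ is a rational section of a constant power of
$L$, and it has order zero along $W_j$. If $f$ is a local section of $\cR^w$, then
$(f/f_0)^{N'}s'$ has divisor $N'(\dv f+\Delta-w\Gamma)\geq0$, so it is regular. Thus
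$f\mapsto(f/f_0)|_{W_j}$ maps $\cR^w$ to the root sheaf on $W_j^\nu$ defined by $N'$
and $s'|_{W_j}$. For fixed $w$, the common kernel of these maps is $\cR^{w+1/N'}$.
\end{proof}

Let $\cG$ be an envelope on $X$. Each $\nu_j$ factors through the normalization
$\widetilde X$. So the saturation of a subsheaf of $\cG$ is an
$\cO_{\widetilde X}$-module. Suppose that $\sigma$ is a section of $L^m$ on
$\widetilde X$, nonzero on every component, and let $Z\subset X$ be the reduced image
of its zero set. Applying Proposition \ref{chain} on each $V_j$, with a common $N'$,
we obtain a filtration of $\cG/\sigma\cG$ whose associated graded sheaf embeds in an
envelope $\cG'$ on $Z$.

\begin{corollary}\label{upper}
Let $\cG$ be an envelope on $X$, with $d=\dim X\geq1$. There is a constant $C$ such
that for every coherent $E\subseteq\cG$ and every constant $t$,
$$h^0(E(t))\leq e(E)\,t_+^d/d!+C(t_++1)^{d-1},\qquad t_+=\max\{t,0\}.$$
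\end{corollary}

\begin{proof}
Saturating $E$, we may assume that $X$ is normal and connected and that $\cG/E$ is
torsion-free. If no $V_j$ carries a nonzero section of a constant positive power of
$L$, then \eqref{power} gives $h^0(\cG(t))\leq r$. Otherwise, taking a norm, we get
$0\neq\sigma\in H^0(X,L^m)$ with $m\geq1$ constant.

The sheaf $E/\sigma E$ embeds in $\cG/\sigma\cG$. It therefore has a filtration
whose associated graded sheaf is a subsheaf $E'$ of $\cG'$, with $e(E')=m\,e(E)$.
Hence
$$h^0(E(t))\leq h^0(E(t-m))+h^0(E'(t)).$$
By \eqref{power}, $h^0(E(t))=0$ for $t$ below a constant depending only on $\cG$.
The result follows by induction and summation. For $d=1$ we use
$h^0(E'(t))=e(E')$.
\end{proof}

Call a normal variety $V$ of dimension $d$ and bounded degree \emph{full} if some
root sheaf $\cR$ on it attains this bound, that is, if
$\limsup_{t\to\infty}h^0(\cR(t))/t^d=L^d/d!$. A point is full.

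\begin{corollary}\label{full}
Let $V$ be full of dimension $d\geq1$.
\newline 1) For every $\sigma$ as in Proposition \ref{chain}, each $W_j^\nu$ is full.
\newline 2) Let $V\to Y$ be a finite surjection onto a normal variety, and let
$B\subsetneq Y$ be a subvariety of bounded degree. Then some constant positive power
of $L$ has a nonzero section on $Y$ which vanishes on $B$.
\end{corollary}

\begin{proof}
Let $\cR$ attain the bound. The difference $h^0(\cR(t))-h^0(\cR(t-m))$ is at most
the sum of the numbers of sections of the root sheaves in Proposition \ref{chain},
twisted by $L^t$. Each of these sheaves satisfies Corollary \ref{upper}, and their
multiplicities add up to $mL^d$. If one of them failed to attain its bound,
summation would show that $\cR$ fails to attain its own. This proves the first
statement.

The degree $n$ of $V\to Y$ is bounded. The norm $H^0(V,L^t)\to H^0(Y,L^{nt})$ is a
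homogeneous polynomial map which vanishes only at zero, so
$h^0(Y,L^{nt})\geq h^0(V,L^t)$. By \eqref{power} there is therefore $\epsilon>0$ with
$h^0(Y,L^t)\geq\epsilon t^d$ for infinitely many constants $t$. By Lemma
\ref{degree}, $h^0(B,L^t)=O(t^{d-1})$. The second statement follows.
\end{proof}

We now apply the same chain to Hilbert polynomials. Step 2 below adapts Mumford's
argument for bounding regularity \cite[Lecture 14]{Mu}. We use his theorem in the
following form \cite[Theorem 1.8.5]{L}. If $A$ is ample and globally generated, and
$H^i(G\otimes A^{-i})=0$ for all $i>0$, then $G$ is globally generated and
$H^0(A)\otimes H^0(G)\to H^0(G\otimes A)$ is onto.

\begin{theorem}\label{lex}
Let $\cG$ be an envelope on $X$ in which every $V_j$ is full. Let $E\subseteq\cG$ be
a coherent subsheaf, and put $F=\cO_X\oplus E$.
\newline 1) We have $P_F\preceq0$.
\newline 2) If $P_F$ is bounded, then some constant positive power of $L$ is
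globally generated on $X$, and there is a constant $t_0$ such that $H^i(F(t))=0$ for
all $i>0$ and all $t\geq t_0$.
\end{theorem}

\begin{proof}
We use induction on $d=\dim X$; the case $d=0$ is clear. View $F$ as a subsheaf of
the envelope $\big(\bigoplus_j\nu_{j*}\cO_{V_j}\big)\oplus\cG$. Its saturation has
the form $\widetilde F=\cO_{\widetilde X}\oplus\widetilde E$. Call $\sigma$
\emph{allowed} if it is a section of $L^m$ on $\widetilde X$, with $m\geq1$
constant, which is nonzero on each component. By Corollary \ref{full} (2), every
subvariety of $\widetilde X$ of dimension less than $d$ and bounded degree lies in
the zero set of an allowed section.

\emph{Step 1.} Let $\sigma$ be allowed, let $Z\subset X$ be the reduced image of its
zero set, and put $G=F/(F\cap\sigma\widetilde F)$. Since $\widetilde F$ is
saturated, the chain of Proposition \ref{chain} induces a filtration of $G$. The
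first step on the summand $\cO_X$ gives $\cO_Z$. So the associated graded sheaf has
the form $\cO_Z\oplus E'$, where $E'$ lies in an envelope on $Z$. The varieties in
that envelope are full, by Corollary \ref{full} (1).

By induction $P_G\preceq0$. Suppose that $P_G$ is bounded. Then there are constants
$m'$ and $t_0$ such that $L^{m'}|_Z$ is globally generated and all the graded pieces
have no higher cohomology in degrees $t\geq t_0$. In those degrees $G(t)$ has no
higher cohomology, and $H^0(G(t))\to H^0(\cO_Z(t))$ is onto. We record a consequence:
\begin{itemize}
\item[$(*)$] If $P_G$ is bounded, $\sigma$ is a section on $X$, and
$H^0(F(t))\to H^0(G(t))$ is onto for some positive $t\geq t_0$ divisible by $mm'$,
then $L^t$ is globally generated.
\end{itemize}
Indeed, the sections of $L^t$ generate it along $Z$, and $\sigma^{t/m}$ generates it
elsewhere.

\emph{Step 2.} Assume that $X=\widetilde X$ and $F=\widetilde F$. Then
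$G=F/\sigma F$ and $P_G(t)=P_F(t)-P_F(t-m)$. If $P_G$ is unbounded, its highest
unbounded coefficient has the same sign as that of $P_F$, and we are done. So assume
that $P_G$ is bounded. Then all coefficients of $P_F$ except possibly the constant
term are bounded.

For $t\geq t_0$, the map $H^i(F(t-m))\to H^i(F(t))$ is onto for $i=1$ and bijective
for $i\geq2$. By Serre vanishing, $H^i(F(t))=0$ for $i\geq2$ and $t\geq t_0$. Hence
$P_F(t_0)\leq h^0(F(t_0))$, which is bounded by Corollary \ref{upper}. Thus the
constant term is bounded above, and $P_F\preceq0$.

Suppose that $P_F$ is bounded. Then $h^1(F(t))$ is bounded for each constant
$t\geq t_0$, and it is nonincreasing along each residue class modulo $m$. It
therefore stabilizes, and
$$\rho_t:H^0(F(t))\to H^0(G(t))$$
is onto for every sufficiently large constant $t$. By $(*)$, some $A=L^b$ with $b$
constant is globally generated. Choose a constant $t_1\geq t_0+db$ such that $\rho_t$
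is onto for $t_1\leq t<t_1+b$. By Mumford's theorem, $\rho_t$ is onto for all
$t\geq t_1$. Hence $H^1(F(t-m))\to H^1(F(t))$ is injective for all $t\geq t_1$, and
Serre vanishing shows that these groups are zero.

\emph{Step 3.} In general, put $Q_\sigma=(\sigma\widetilde F+F)/F$, a sheaf of
dimension less than $d$. Choose an allowed $\sigma$ for which $\dim Q_\sigma$ is
least. We claim that either $Q_\sigma=0$, or the leading coefficient of
$P_{Q_\sigma}$ is unbounded.

Suppose not. Then the support of $Q_\sigma$ has a bounded number of components of top
dimension, each of bounded degree, and $Q_\sigma$ has length at most a constant
$\ell$ at their generic points. Let $\zeta$ be such a point. Write $R=\cO_{X,\zeta}$,
let $\widetilde R$ be its normalization, and trivialize $L$ at $\zeta$. The module
$(\sigma\widetilde R+R)/R$ is a summand of $(Q_\sigma)_\zeta$, so its length is at
most $\ell$.

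The ideal $\sigma\widetilde R$ maps onto the product of the residue fields at those
maximal ideals of $\widetilde R$ which do not contain $\sigma$. The degrees of these
fields over the residue field of $R$ therefore add up to at most $\ell+1$. So the
corresponding subvarieties of $\widetilde X$ are bounded in number and in degree.
Multiplying $\sigma$ by an allowed section can only shrink $Q_\sigma$. We may thus
assume that $\sigma$ lies in the Jacobson radical of $\widetilde R$, for each
$\zeta$.

Now $R'=R+\sigma\widetilde R$ is a ring, and $R'/R$ has length at most $\ell$. The
conductor $\mathfrak c=R:_RR'$ is an ideal of $R'$. Since $R/\mathfrak c$ embeds in
$(R'/R)^\ell$, the ring $R'/\mathfrak c$ has length at most $n=\ell^2+\ell$. Hence
$\sigma^n\in\mathfrak c$, so $\sigma^n$ lies in the maximal ideal of $R$. Then
$\sigma^{n\ell}$ kills $(Q_\sigma)_\zeta$, which means that
$\sigma^{n\ell+1}\widetilde F\subseteq F$ at $\zeta$. This holds for each $\zeta$, so
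$Q_{\sigma^{n\ell+1}}$ has smaller dimension than $Q_\sigma$. This contradiction
proves the claim.

\emph{Step 4.} For the section chosen in Step 3,
$$P_F(t)=P_G(t)+P_{\widetilde F}(t-m)-P_{Q_\sigma}(t).$$
The three terms $P_G$, $P_{\widetilde F}(t-m)$ and $-P_{Q_\sigma}$ are $\preceq0$, by
Steps 1, 2 and 3 respectively. Hence $P_F\preceq0$.

If $P_F$ is bounded, then so are all three terms, and $Q_\sigma=0$. In this case
$\sigma$ is a section on $X$, and we have an exact sequence
$$0\to\widetilde F(-m)\to F\to G\to0.$$
Steps 1 and 2 give the vanishing of higher cohomology, and $(*)$ gives global
generation.
\end{proof}

\section{Main Result}

We keep the conventions of Discussion \ref{ultra}, and now fix the characteristic
$p$. Let $V$ be a normal variety of dimension $d\geq2$ for which $L^d$ and
$K_V\cdot L^{d-1}$ are bounded above. By Theorem \ref{RR} and Corollary \ref{upper},
the two leading coefficients of $P_V$ are bounded and
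\begin{equation}\label{asymp}
\lim_{t\to\infty}h^0(V,L^t)/t^d=L^d/d!.
\end{equation}
In particular $V$ is full, so $P_V\preceq0$ by Theorem \ref{lex}. We must rule out an
unbounded negative coefficient. For this we compare $\cO_V$ with the torsion-free
sheaf
$$\cE=\begin{cases}\omega^\circ&\text{if }p=0,\\
\Fr_*\cO_V&\text{if }p>0,\end{cases}$$
where $\Fr$ is the Frobenius morphism. Let $n$ be its rank. If $p=0$, then $n=1$, and
$P_\cE$ is bounded by Theorem \ref{RR}. If $p>0$, then $n=p^d$ and
$P_\cE(t)=P_V(pt)$.

\begin{proposition}\label{generate}
Let $0\neq\sigma\in H^0(V,L^m)$, with $m\geq1$ a constant. There is a constant $t$
such that $\cE(t)$ is generated by global sections at the generic point of every
component of $\dv(\sigma)$.
\end{proposition}

\begin{proof}
Let $\cF=\cO_V$ if $p=0$, and $\cF=\cE$ if $p>0$. In both cases $\cF$ is an envelope
of rank $n$. By Proposition \ref{chain} and Corollary \ref{upper}, every subsheaf $H$
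of $\cF/\sigma\cF$ satisfies
\begin{equation}\label{sub}
h^0(H(t))\leq e(H)\,t^{d-1}/(d-1)!+O(t^{d-2}),
\end{equation}
with an error term independent of $H$. Here $e(H)$ is computed in dimension $d-1$, so
$e_0=e(\cF/\sigma\cF)=mnL^d$.

Let $U_t$ be the image of $H^0(\cF(t))$ in $H^0((\cF/\sigma\cF)(t))$. Its dimension
is $h^0(\cF(t))-h^0(\cF(t-m))$. By \eqref{asymp} and summation, there are arbitrarily
large constants $t$, divisible by $m$, with
\begin{equation}\label{large}
\dim U_t\geq(e_0-\tfrac12)\,t^{d-1}/(d-1)!.
\end{equation}
For large such $t$, \eqref{sub} shows that the subsheaf generated by $U_t$ has
multiplicity $e_0$. By Nakayama's lemma, $\cF(t)$ is then generated at the generic
points of $\dv(\sigma)$. This proves the proposition for $p>0$.

Let $p=0$, and let $W$ be a component of $\dv(\sigma)$. The kernel of
$\cO_V/\sigma\cO_V\to\cO_W$ has multiplicity at most $e_0-1$. By \eqref{sub} and
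\eqref{large}, the image of $U_t$ in $H^0(W,L^t)$ has dimension at least
$t^{d-1}/(3(d-1)!)$ for large such $t$. By Lemma \ref{degree}, it then defines a
generically finite map on $W$. Fix one $t$ which works for every $W$.

Let $x$ be a general point of $W$; it is a smooth point of $V$. Let $\fb$ be the base
ideal of the sections of $L^t$ which vanish at $x$. These include $\sigma^{t/m}$, so
$x$ is an isolated zero of $\fb$. Take a resolution $\pi:V'\to V$ with
$\fb\cO_{V'}=\cO(-B)$, and put
$\cJ=\pi_*\cO(K_{V'}-dB)\subseteq\omega^\circ$. Since $\fb\subseteq\m_x$, we have
$\cJ_x\subseteq\m_x\omega^\circ_x$, and $x$ is isolated in the support of
$\omega^\circ/\cJ$. The divisor $d(tL-B)+L$ is nef and big on $V'$. So
$H^1(\cJ(dt+1))=0$, by Kawamata--Viehweg vanishing and the Leray spectral sequence.
It follows that $\omega^\circ(dt+1)$ is generated at $x$.
\end{proof}

\begin{proposition}\label{sequence}
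There are constants $a,b$ and an exact sequence
$$0\to\cO_V^{\oplus n}\to\cE(a)\oplus\cE(b)\to\cQ\to0$$
in which $\cQ$ embeds in a direct sum of boundedly many constant powers of $L$.
\end{proposition}

\begin{proof}
By Proposition \ref{generate}, for some constant $a$ there are sections
$g_1,\dots,g_n$ of $\cE(a)$ which form a basis at the generic point of $V$. Let $G$ be
the divisor of $g_1\wedge\dots\wedge g_n$. Its degree is determined by $a$, $n$ and
the two leading coefficients of $P_\cE$ and $P_V$, so it is bounded. By Corollary
\ref{full} (2), there are a constant $c\geq1$ and $0\neq\tau\in H^0(V,L^c)$ with
$\dv(\tau)\geq G$. By Cramer's rule, taking coordinates in the basis $g_i$ and
multiplying by $\tau$ gives an embedding
$\cE(a)\subseteq\cO_V(c)^{\oplus n}$ in codimension one. It extends over $V$ by
normality.

Apply Proposition \ref{generate} to $\tau$. For some constant $b$, general sections
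$g'_1,\dots,g'_n$ of $\cE(b)$ form a basis at each generic point of $\dv(\tau)$. The
sections $s_i=(g_i,g_i')$ of $\cE(a)\oplus\cE(b)$ are then linearly independent in
the fiber at every point of codimension at most one. So the free subsheaf which they
generate agrees with its saturation in codimension one. A free sheaf on a normal
variety is reflexive, so this subsheaf is saturated.

Finally, $\cE(a)\oplus\cE(b)$ embeds in a sum $S$ of $2n$ constant powers of $L$.
The map $u\mapsto s_1\wedge\dots\wedge s_n\wedge u$ has the saturated subsheaf as its
kernel, and so it embeds $\cQ$ in $\bigwedge^{n+1}S$.
\end{proof}

We can now prove the theorem stated in the introduction.

\begin{theorem}\label{main}
For fixed $d$, $v$, $\kappa$ and $p$, there is an integer $m$ such that every normal
polarized variety $(V,L)$ of dimension $d$ and characteristic $p$, with $L^d\leq v$
and $K_V\cdot L^{d-1}\leq\kappa$, has $L^t$ very ample and without higher cohomology
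for all $t\geq m$. Only finitely many polynomials $P_V$ occur.
\end{theorem}

\begin{proof}
For $d=1$ the genus is bounded, and the result follows from Riemann--Roch. Let
$d\geq2$, and suppose that no $m$ exists. Choose a sequence $(V,L)$ whose $i$th term
violates the conclusion for some $t\geq i$. Take $\cQ$ as in Proposition
\ref{sequence}. Since $V$ is full, Theorem \ref{lex} applies to $F=\cO_V\oplus\cQ$,
and
$$P_F(t)=P_\cE(t+a)+P_\cE(t+b)-(n-1)P_V(t).$$

If $p=0$, then $n=1$ and $P_\cE$ is bounded. Hence $P_F$ is bounded.

If $p>0$, then
$$P_F(t)=P_V(p(t+a))+P_V(p(t+b))-(p^d-1)P_V(t).$$
Suppose that $P_V$ is unbounded, and let $c_jt^j$ be its highest unbounded term. Then
$j\leq d-2$, and $c_j\to-\infty$ because $P_V\preceq0$. The coefficients of $P_F$ in
degrees above $j$ are bounded. Its coefficient in degree $j$ differs by a bounded
amount from
$$(2p^j-p^d+1)\,c_j.$$
Since $2p^j-p^d+1\leq-1$, this coefficient tends to $+\infty$, contradicting Theorem
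\ref{lex} (1). Hence $P_V$ is bounded, and so is $P_F$.

In either case, Theorem \ref{lex} (2) gives constants $b'$ and $t_0$ such that
$A=L^{b'}$ is globally generated and $L^t$ has no higher cohomology for all
$t\geq t_0$. Let $\phi:V\to\mathbb P^r$ be the finite morphism defined by $A$, and
let $t\geq t_0+db'$. By Mumford's theorem $\phi_*L^t$ is globally generated. So the
sections of $L^t$ surject onto its restriction to each scheme-theoretic fiber of
$\phi$. A subscheme of length two either lies in such a fiber or is separated by $A$,
and therefore $L^t\otimes A$ is very ample. Thus the conclusion holds for all
$t\geq t_0+(d+1)b'$ and infinitely many indices, a contradiction.

For the last assertion, Lemma \ref{degree} gives $0\leq P_V(t)\leq vt^d+d$ for
$t=m,\dots,m+d$. These integer values determine $P_V$.
\end{proof}

\begin{corollary}\label{volume}
Fix $d$, $r$, $v$ and the characteristic. Each of the following classes of normal
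projective $d$-folds embeds in a fixed projective space with finitely many Hilbert
polynomials.
\newline 1) Those for which $rK_V$ is Cartier, $K_V$ or $-K_V$ is ample, and
$|K_V^d|\leq v$.
\newline 2) Those with an ample line bundle $L$ such that $L^d\leq v$ and
$K_V\cdot L^{d-1}\leq0$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main}, taking $L=\cO(\pm rK_V)$ in the first case.
\end{proof}

\begin{remark}
Normality cannot be dropped. For $d\geq2$, glue $N$ disjoint pairs of points of
$\mathbb P^d$ and descend $\cO(1)$. The resulting varieties are smooth in
codimension one and have Hilbert polynomial $\binom{t+d}{d}-N$. They are full, so
Theorem \ref{lex} applies to suitable descents through their normalization
$\mathbb P^d$, and the constant term tends to $-\infty$ as that theorem allows. What
fails is Proposition \ref{sequence}.
\end{remark}

\begin{remark}
To compare with Theorem \ref{km}, note that the proof for smooth varieties applies a
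vanishing theorem to the line bundles $K_V+tL$, and recovers $P_V$ by Serre duality.
For singular $V$, vanishing controls only $\omega^\circ$, whose Hilbert polynomial
does not determine $P_V$. Proposition \ref{sequence} and Theorem \ref{lex} take the
place of duality. In positive characteristic the vanishing theorem is replaced by a
count of Hilbert--Kunz type: Frobenius multiplies the rank by $p^d$, but multiplies
the coefficient of $t^j$ only by $p^j$.
\end{remark}

\begin{remark}
The bounds of Sections 1 and 2 do not depend on the characteristic. The dependence of
$m$ on $p$ arises only in this section, where the rank of $\Fr_*\cO_V$ must be
bounded. We do not know whether it can be removed.
\end{remark}

\end{document}
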